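# The sharp Hölder exponent for uniqueness of viscosity solutions of nonlocal Isaacs equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider uniformly elliptic integro-differential Isaacs equations of order $\sigma\in(0,2)$ whose kernels are $\gamma$-Hölder in $x$ and merely measurable in the jump variable. We prove that viscosity solutions of the Dirichlet problem are unique throughout this class if and only if $\gamma\ge 1-1/\sigma$. Above this threshold, comparison holds for semicontinuous sub- and supersolutions. Below it, in every dimension, there is a Dirichlet problem with a continuum of $C^1$ viscosity solutions.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be bounded and open, $\sigma\in(0,2)$ and $\gamma\in(0,1]$. Write
$$\nu(dz)=\frac{dz}{|z|^{d+\sigma}},\qquad \langle k,q\rangle=\int kq\,d\nu,\qquad \|q\|=\int|q|\,d\nu .$$
Let $\delta u(x,z)=u(x+z)+u(x-z)-2u(x)$ and $\delta u(x)=\delta u(x,\cdot)$. We study the equation
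$$Iu(x):=\inf_a\sup_b\big\{\langle k_{ab}(x,\cdot),\delta u(x)\rangle-c_{ab}(x)u(x)+f_{ab}(x)\big\}=0\quad\text{in }\Omega. \tag{1}$$
The index sets are arbitrary, and we assume:

- **(A1)** $k_{ab}(x,\cdot)$ is Borel and even, and $0<\lambda\le k_{ab}\le\Lambda$.
- **(A2)** $|k_{ab}(x,z)-k_{ab}(y,z)|\le L|x-y|^\gamma$.
- **(A3)** $0\le c_{ab}\le C$, the functions $c_{ab},f_{ab}$ have a common modulus of continuity $\omega$, and $I0$ is bounded.

Viscosity solutions are defined as in [3]. A bounded upper semicontinuous $u:\mathbb R^d\to\mathbb R$ is a *subsolution* if $I(\varphi1_U+u1_{U^c})(x)\ge0$ whenever $\varphi\in C^2$ touches $u$ from above at $x\in\Omega$ in a neighbourhood $U$ of $x$. Supersolutions are defined symmetrically, and a solution is both.

### Previous results

Whether comparison holds for $x$-dependent Lévy measures that are not given in Lévy–Itô form is a well-known open problem; see [15] and the introductions of [4, 5]. The following is known.

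- Comparison holds for translation-invariant equations (Caffarelli–Silvestre [3]). It also holds for Lévy–Itô operators with Lipschitz jump maps (Jakobsen–Karlsen [7], Barles–Imbert [2]).
- It holds for $\sigma<1$ and $\gamma=1$, even for degenerate kernels (Sayah [14], Guillen–Mou–Święch [5]).
- For higher orders, Mou–Święch [11] and [5] prove comparison when one of the two functions is a priori regular. This gives uniqueness for a class of uniformly elliptic equations. For kernels as in (A1)–(A2) with arbitrary ellipticity ratio, that route needs, to my knowledge, $\gamma>\sigma-1$.
- Ciomaga–Lê–Ley–Topp [4] treat semicontinuous functions and all orders, but need a superlinear coercive Hamiltonian in the equation.

I know of no earlier example of nonuniqueness under (A1)–(A3). For second-order Isaacs equations, uniqueness is known for $\gamma>1/2$ (Ishii–Lions [6]) and for $\gamma$ slightly below $1/2$ (see Krylov [9]).

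### New results

**Theorem 1.** *Assume (A1)–(A3). Let $u$ be a subsolution and $v$ a supersolution of (1), with $u\le v$ outside $\Omega$. Then $u\le v$ in each of the following cases:*

1. *$\gamma>1-1/\sigma$;*
2. *$\gamma=1-1/\sigma$ and one of $u,v$ is a solution.*

**Theorem 2.** *Let $d\ge1$, $\sigma\in(1,2)$, $0<\gamma<1-1/\sigma$, $\kappa\ge0$ and $\Omega=(-2,2)^d$. There are*

- *an operator $I$ satisfying (A1)–(A3), with $c_{ab}\equiv\kappa$, each $f_{ab}$ constant, and $I0=0$,*
- *functions $V\in C_c^1(\mathbb R^d)$ and $0\not\equiv\Psi\in C^1_c(\Omega)$,*

*such that $V+t\Psi$ is a viscosity solution of (1) for all small $|t|$. If moreover $\gamma<d/(2d+4)$, one can take all $f_{ab}=0$.*

Thus, in every dimension, **uniqueness holds throughout the class (A1)–(A3) if and only if $\gamma\ge1-1/\sigma$.** For $\sigma\le1$ every Hölder exponent suffices. If $d\ge4(\sigma-1)/(2-\sigma)$, the threshold is already sharp among equations with $f_{ab}=0$.

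The ratio $\Lambda/\lambda$ in Theorem 2 is large and depends on the parameters. When $d/(2d+4)\le\gamma<1-1/\sigma$, the constants $f_{ab}$ in the example need not be bounded uniformly in $a,b$. I do not decide whether such a bound restores uniqueness in that range.

### Sources of the ideas

The starting point is the device Paczka [13] uses to represent $G$-Lévy processes: write a whole family of Lévy measures as images of one reference measure under quantile maps. Applied on each ray, it puts (1) in Lévy–Itô form with no loss of Hölder exponent.

The use of couplings in the doubling of variables comes from [5]. The concave penalization comes from [6] and [1]. Building an Isaacs operator around a prescribed function, one pair of points at a time, follows Nadirashvili–Vlăduţ [12]. The exponent $1-1/\sigma$ also occurs in pathwise uniqueness for one-dimensional equations driven by spectrally positive stable processes [10].

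## 2. Proof of Theorem 1

### 2.1 Transport to a single measure

**Lemma 3.** *Let $k$ satisfy (A1)–(A2). There are Borel maps $j_x$ with $(j_x)_\#\nu=k(x,\cdot)\nu$ such that*
$$\lambda^{1/\sigma}|z|\le|j_x(z)|\le\Lambda^{1/\sigma}|z|,\qquad |j_x(z)-j_y(z)|\le C|x-y|^\gamma|z|,$$
*where $C=C(\sigma,\lambda,\Lambda,L)$. If $k(x,z)$ is independent of $x$ for $|z|\ge\rho$, then $j_x(z)=j_y(z)$ for $|z|\ge\lambda^{-1/\sigma}\rho$.*

*Proof.* For a unit vector $e$ let $G_x(t)=\sigma\int_t^\infty k(x,se)s^{-1-\sigma}ds$. This is a decreasing bijection of $(0,\infty)$, and $\lambda t^{-\sigma}\le G_x(t)\le\Lambda t^{-\sigma}$. Define $j_x(se)=T_xe$ by $G_x(T_x)=s^{-\sigma}$.

On each ray this map matches the tails of the two measures, which gives the push-forward property. The bounds on $|j_x|$ and the last assertion are immediate. Since $G_x(T_x)=G_y(T_y)$,
$$\lambda|T_x^{-\sigma}-T_y^{-\sigma}|\le|G_x(T_x)-G_x(T_y)|=|G_y(T_y)-G_x(T_y)|\le L|x-y|^\gamma T_y^{-\sigma}.$$
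Both $T_x$ and $T_y$ are comparable to $s$, so $|T_x-T_y|\le C|x-y|^\gamma s$. ∎

### 2.2 Doubling the variables

If a subsolution $u$ is touched from above at $x\in\Omega$ by $\varphi\in C^2$, then $\delta u(x)\in L^1(\nu)$ and $Iu(x)\ge0$ classically (cf. [3]). To see this, let $u_\rho$ equal $\varphi$ in $B_\rho(x)$ and $u$ elsewhere. As $\rho\downarrow0$ we have $\delta u_\rho(x)\downarrow\delta u(x)$ and $\delta u_\rho(x,z)\le C\min(1,|z|^2)$. The inequality $Iu_\rho(x)\ge0$ bounds $\|(\delta u_\rho(x))_-\|$, so the convergence holds in $L^1(\nu)$. The same argument applies to supersolutions.

Suppose that $M=\sup(u-v)>0$. We modify $u$ and $v$ away from $\overline\Omega$ in two steps.

First, add to $u$ a smooth function $g\not\equiv0$ with $0\le g\le M/2$ and compact support disjoint from $\overline\Omega$. This raises $Iu$ by at least a positive constant in $\Omega$. Next, let $N$ bound $|u|$ and $|v|$, and set $u=-N$, $v=N$ outside a large closed ball. This changes $Iu$ and $Iv$ by an arbitrarily small amount.

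We now have $u-v\le M/2$ outside $\Omega$. Moreover, there is $\varsigma>0$ such that $Iu(x)-Iv(y)\ge\varsigma$ whenever $u$ is touched from above at $x\in\Omega$ and $v$ from below at $y\in\Omega$. By semicontinuity and compactness, there are a compact $K\subset\Omega$ and $h_0\in(0,1)$ such that
$$u(x)-v(y)\ge M,\quad |x-y|\le h_0\quad\Longrightarrow\quad x,y\in K.$$

Let $\phi\ge0$ be smooth with $\phi(0)=0$. The function $u(x)-v(y)-\phi(x-y)$ attains its maximum, which is at least $M$, at some $(x,y)$. Put $h=x-y$. Then $\phi(h)\le2N$ and
$$\delta u(x,z)-\delta v(y,z')\le\delta\phi(h,z-z')\qquad\text{for all }z,z'. \tag{2}$$
If $|h|\le h_0$, then $u(x)>v(y)$ and (A3) give
$$\varsigma\le\sup_{a,b}D[k_{ab}]+(N+1)\omega(|h|), \tag{3}$$
where $D[k]=\langle k(x,\cdot),\delta u(x)\rangle-\langle k(y,\cdot),\delta v(y)\rangle$. All estimates below are uniform in $k=k_{ab}$.

### 2.3 The case $\gamma>1-1/\sigma$

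Choose $\vartheta$ with $\sigma(1-\gamma)<\vartheta<\min(1,\sigma)$, and take
$$\phi(h)=\Gamma\big[(\varepsilon^2+|h|^2)^{\vartheta/2}-\varepsilon^\vartheta\big].$$
At the maximum point put $\rho=(\varepsilon^2+|h|^2)^{1/2}$, so that $\rho^\vartheta\le2N/\Gamma+\varepsilon^\vartheta$. The constants $c,C$ below do not depend on $\Gamma$ or $\varepsilon$.

Using the Hessian of $\phi$ for $|\zeta|\le\rho/2$, and its $\vartheta$-Hölder continuity otherwise, we get
$$|\delta\phi(h,\zeta)|\le C\Gamma\rho^\vartheta\min\big(|\zeta/\rho|^2,|\zeta/\rho|^\vartheta\big). \tag{4}$$
Apply Lemma 3 to $k-\lambda/2$. By (2), (4), the scaling of $\nu$ and $\vartheta<\sigma<2$,
$$D[k-\lambda/2]\le\int\delta\phi\big(h,j_x(z)-j_y(z)\big)\,\nu(dz)\le C\Gamma\rho^\vartheta\big(|h|^\gamma/\rho\big)^\sigma\le C\Gamma\rho^{\vartheta-\sigma+\gamma\sigma}.$$

Taking $z'=z$ in (2) gives $D[\lambda/2]\le0$. This can be improved when $|h|\ge R_0\varepsilon$, where $R_0=2\sqrt{2/(1-\vartheta)}$. In that case the second derivative of $t\mapsto(\varepsilon^2+t^2)^{\vartheta/2}$ is at most $-c|h|^{\vartheta-2}$ on $[|h|/2,3|h|/2]$. Let $e=h/|h|$. Take $z'=z-2(z\cdot e)e$ for $|z|<|h|/4$, and $z'=z$ otherwise. This map preserves $\nu$, so
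$$D[\lambda/2]\le-c\Gamma|h|^{\vartheta-2}\int_{|z|<|h|/4}(z\cdot e)^2d\nu\le-c\Gamma\rho^{\vartheta-\sigma}.$$

Hence (3) becomes
$$\varsigma\le\Gamma\rho^{\vartheta-\sigma}\big(C\rho^{\gamma\sigma}-c\,1_{\{|h|\ge R_0\varepsilon\}}\big)+(N+1)\omega(\rho).$$
Fix $\Gamma$ so large that, for all small $\varepsilon$, we have $\rho\le h_0$, $C\rho^{\gamma\sigma}\le c$ and $(N+1)\omega(\rho)\le\varsigma/2$. Then $|h|\ge R_0\varepsilon$ is impossible. So $\rho\le C\varepsilon$, and $\varsigma/2\le C\Gamma\varepsilon^{\vartheta-\sigma+\gamma\sigma}\to0$ as $\varepsilon\to0$. This is a contradiction.

### 2.4 The case $\gamma=1-1/\sigma$

Here $\sigma>1$. We use the following result.

> **Kriventsov [8, Theorem 4.1].** Let $\sigma>1$. There are $\alpha,\eta>0$ with the following property. Let $J$ be a nonlocal operator on $B_1$, uniformly elliptic with respect to the kernels in (A1), with $J0$ bounded. Suppose $\|J-J_{x_0}\|_\sigma<\eta$ for all $x_0\in B_{1/2}$. Then every bounded viscosity solution of $|Jv|\le C_0$ in $B_1$ lies in $C^{1,\alpha}(B_{1/2})$.

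Here $J_{x_0}$ is $J$ with coefficients frozen at $x_0$. The norm $\|\cdot\|_\sigma$ is the operator norm on $C^2$ test functions, taken uniformly over rescalings to smaller balls [8, §2.3].

Suppose $v$ is a solution; the other case is symmetric. Absorb $-c_{ab}v$ into $f_{ab}$, and rescale a ball of small radius $s$ in $\Omega$ to $B_1$. The resulting operator satisfies
$$|J\varphi(x)-J_{x_0}\varphi(x)|\le Cs^\gamma\|\delta\varphi(x)\|+Cs^\sigma,$$
and this bound persists under further rescaling to smaller balls. So the theorem applies for small $s$, and $v\in C^{1,\alpha}_{\rm loc}(\Omega)$.

Now use §2.2 with $\phi(h)=|h|^2/(2\varepsilon)$. For small $\varepsilon$ we have $x,y\in K$ and $h/\varepsilon=Dv(y)$, so $|h|\le C\varepsilon$. Fix a small $\rho>0$ and write $k=k^1+k^2$, where $k^2=(k-\lambda)1_{\{|z|\ge\rho\}}\ge0$. By (2), $\delta u(x)\le\delta v(y)$, and therefore $D[k^2]\le C\rho^{-\sigma}|h|^\gamma$.

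Apply Lemma 3 to $k^1$. We claim that
$$\delta u(x,j_x)-\delta v(y,j_y)\le\min\big(|j_x-j_y|^2/\varepsilon,\ C\rho^\alpha|j_x-j_y|\big).$$
The first bound is (2). For the second, the left side is at most $\delta v(y,j_x)-\delta v(y,j_y)$. The two maps differ only where both have size at most $C\rho$, and there the gradient of $\delta v(y,\cdot)$ is at most $C\rho^\alpha$.

Integrating, and using $\gamma\sigma=\sigma-1$,
$$D[k^1]\le C|h|^{\gamma\sigma}\varepsilon^{1-\sigma}\rho^{\alpha(2-\sigma)}\le C\rho^{\alpha(2-\sigma)}.$$
Letting $\varepsilon\to0$ and then $\rho\to0$ contradicts (3). ∎

**Remark.** For $\sigma>1$, part 1 also holds for non-even kernels, with $\delta u(x,z)$ replaced by $u(x+z)-u(x)-Du(x)\cdot z\,1_{\{|z|<1\}}$. To see this, compensate all jumps, at the cost of a bounded $\gamma$-Hölder drift. The right side of (2) becomes $\phi(h+\zeta)-\phi(h)-D\phi(h)\cdot\zeta$, with $\zeta=z-z'$. It obeys (4) with $|\zeta/\rho|$ in place of $|\zeta/\rho|^\vartheta$, and this is still $\nu$-integrable. The drift contributes at most $C\Gamma\rho^{\vartheta-1+\gamma}\le C\Gamma\rho^{\vartheta-\sigma+\gamma\sigma}$. The rest of §2.3 is unchanged.

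## 3. Proof of Theorem 2

Put $\tau=\gamma/(1-\gamma)$, so that $\tau<\sigma-1$. We build self-similar functions $V,\Psi$ that are smooth off a Cantor set $S$. No test function will touch $V+t\Psi$ on $S$. Two points at distance $h$ from each other, and at distance about $\ell$ from $S$, will be able to share a kernel up to an error $\min(h/\ell,\ell^\tau)\le h^\gamma$.

We treat two cases together. In the *general case* we assume only $\gamma<1-1/\sigma$. In the *homogeneous case* we also assume $\gamma<d/(2d+4)$, which is equivalent to $4\tau<d(1-\tau)$. Choose $\mu>1$ so close to $1$ that
$$\beta:=\mu+\tau<\sigma,\qquad\text{and, in the homogeneous case,}\qquad 2\tau<d(1-\beta/2). \tag{5}$$

Let $Q_s=[-s,s]^d$. The construction depends on a small ratio $r>0$, which is eventually fixed. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $r\to0$ and are uniform in all other variables. Constants $c,C>0$ may depend on $r$, but not on points, levels, or the coefficients $A,B$.

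### 3.1 A bump and a colouring

Fix a radial $w\in C_c^\infty(B_{1/2})$ with $\int w=0$, $\max w=1$ and $\min w=-1$.

**Lemma 4.** *There is $c_0>0$, depending only on $w$, such that for all $A,B\in\mathbb R$ and $h\in\mathbb R^d$,*
$$\int\big(Aw+Bw(\cdot+h)\big)_+\,dx\ge c_0\big(|A+B|+|B|\min(1,|h|)\big).$$

*Proof.* The left side is half the $L^1$ norm of $Aw+Bw(\cdot+h)$. If $|h|\ge1$, the two supports are disjoint and the claim is clear.

Let $|h|<1$. The Fourier transform $\hat w$ is radial and analytic, so it is nonzero on some sphere of radius $\rho\in(0,1]$. Evaluating at a point of that sphere parallel to $h$ bounds the $L^1$ norm below by a multiple of $|A+Be^{it}|$, where $t=\rho|h|$. Finally, $|A+Be^{it}|\ge\max(|B|t/2,\ |A+B|-|B|t)$. ∎

Fix a small $\varepsilon_0\in(0,1)$, independent of $r$, and let $\Pi=100\mathbb Z^d+Q_{50-\varepsilon_0}$. For every $\zeta_0\in\mathbb R^d$ and $s=\pm1$ there is $\zeta$ with
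$$\zeta\in\Pi,\qquad \zeta_0-\zeta\in\Pi,\qquad s\big(w(\zeta)+w(\zeta_0-\zeta)\big)\ge c_0/2. \tag{6}$$
Indeed, this function of $\zeta$ is bounded by $2$ and supported in two balls of total volume at most $2$. By Lemma 4 its positive part has integral at least $2c_0$. The excluded values of $\zeta$ in those balls have measure at most a dimensional constant times $\varepsilon_0$.

Fix a smooth $\chi$ supported in the interior of $Q_{50}$, with $0\le\chi\le1$ and $\chi=1$ on $Q_{50-\varepsilon_0}$.

Let $Z=100r\mathbb Z^d$. We choose a height $P$ and give each $p\in Z$ a *colour* $(s_p,\theta_p)\in\{\pm1\}\times[-5,5]$.

In the general case, take $P=0$ and $(s_p,\theta_p)=(1,0)$.

In the homogeneous case, take $P=100r^{\mu-\tau}=o(1)$. Let $\theta_p$ range over an $(r^\tau/|\log r|)$-net of $[-5,5]$, so that there are $M=O(r^{-\tau}|\log r|)$ colours. Let $n$ be an odd integer comparable to $r^{\beta/2-1}/|\log r|$, so that $(nr)^2=o(r^\beta)$.

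Colour the group $Z/nZ$ independently and uniformly at random. Fix $m\in Z/nZ$ and a colour. There are $(n^d-1)/2$ disjoint pairs $\{p,m-p\}$. The probability that no pair has both members of that colour is at most $\exp(-(n^d-1)/(2M^2))$. By (5), $n^d/M^2$ exceeds a positive power of $1/r$. A union bound over the $n^dM$ choices therefore gives a periodic colouring with the following property.

**(C)** For all $p_+,p_-\in Z$ and every colour, there is $z_1\in Z$ with $|z_1|=O(nr)$ such that $p_++z_1$ and $p_--z_1$ both have that colour.

### 3.2 The functions $V$ and $\Psi$

Let $\pi_p(\xi)=p+r\xi$ and $W(x)=w((x-5e_1)/r)$. Let $T_p$ be the first-order Taylor polynomial of $w$ at $p$. With sums over $p\in Z\cap Q_1$, define $V$ and $\Psi$ by
$$V=W+\sum_p\big[2Ps_p\theta_p\chi+r^\mu V\big]\circ\pi_p^{-1},$$
$$\Psi=w+\sum_p(T_p-w)\,(\chi\circ\pi_p^{-1})+\sum_p\big[Ps_p(100-\theta_p^2)\chi+r^\beta\Psi-\theta_pr^\mu V\big]\circ\pi_p^{-1}.$$

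We solve these equations among $C^1$ functions supported in $Q_{11/2}$. Terms with different $p$ have disjoint supports and $\mu,\beta>1$, so both right sides are contractions. The same observation gives $\|V\|_\infty=1$ and $\operatorname{Lip}V=O(1/r)$. The functions $R=V-W$ and $\Psi$ are supported in $Q_{3/2}$, and
$$\|R\|_\infty=o(1),\qquad \operatorname{Lip}R=o(1/r),\qquad \|\Psi-w\|_\infty=o(1). \tag{7}$$

If $\xi\in Q_2$ and $\xi+z\in\operatorname{supp}W$, then $z\in Q_8\setminus Q_1$ and $W(\xi)=W(\xi-z)=0$. Hence
$$\text{for each }\xi\in Q_2\text{ and each sign, some }z\in Q_8\text{ has }\pm\delta V(\xi,z)\ge1-o(1). \tag{8}$$

A *chart of level $j\ge0$* is a map $\pi=\pi_{p_1}\circ\dots\circ\pi_{p_j}$ with all $p_i\in Z\cap Q_1$. Its *cell* is $\pi(Q_6)$. Cells of the same level are disjoint, and cells of level $1$ lie in $Q_{3/2}$. Let $S$ be the compact set of points that lie in cells of every level. By induction on the level, $V$ and $\Psi$ are smooth off $S$. Since $S$ is covered by the sets $\pi(Q_{3/2})$ of any given level,
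$$\text{a point in no cell of level }j\text{ has distance at least }4r^j\text{ from }S. \tag{9}$$

On $Q_{49}$, the functions $V\circ\pi_p-r^\mu V$ and $(\Psi+\theta_pV)\circ\pi_p-r^\beta\Psi$ are affine. Put $\Theta_\pi=\sum_{i=1}^j\theta_{p_i}r^{(i-1)\tau}$, so that $|\Theta_\pi|\le10$. Iterating, for $\xi\in Q_7$ and $z\in Q_9$,
$$\delta V(\pi\xi,r^jz)=r^{j\mu}\delta V(\xi,z),\qquad \delta(\Psi+\Theta_\pi V)(\pi\xi,r^jz)=r^{j\beta}\delta\Psi(\xi,z). \tag{10}$$

For $x\in\Omega\setminus S$, let $j(x)$ be the largest level of a cell containing $x$, and let $\pi$ be the chart of that cell. Put
$$\ell(x)=r^{j(x)},\qquad \Psi_x=\Psi+\Theta_\pi V.$$
For $i\le j(x)$, the *level-$i$ coordinate* of $x$ is its preimage under the chart of its level-$i$ cell.

### 3.3 Estimates

**Lemma 5.** *Let $x\in\Omega\setminus S$ and $\ell=\ell(x)$. Then $\|\delta V(x)\|\le C\ell^{\mu-\sigma}$ and $\|\delta\Psi_x(x)\|\le C\ell^{\beta-\sigma}$. If $|x'-x|\le r\ell$ and $F\in\{V,\Psi\}$, then*
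$$\|\delta F(x')-\delta F(x)\|\le C|x'-x|\,\ell^{\mu-1-\sigma}.$$

*Proof.* Let $i\le j(x)$ and $z\in r^iQ_9$; for $i=0$, allow any $z$. The numbers $\Theta$ for the cells of $x$ at levels $i$ and $j(x)$ differ by at most $10r^{i\tau}$. So (10) bounds the three integrands, respectively, by
$$Cr^{i\mu},\qquad Cr^{i\beta},\qquad C|x'-x|r^{i(\mu-1)}.$$
For $i=j(x)$, each bound gains a factor $|z/\ell|^2$, by (9) and the smoothness of $V,\Psi$ off $S$. Since $\nu(\mathbb R^d\setminus r^{i+1}Q_9)\le Cr^{-i\sigma}$ and $\mu<\beta<\sigma$, the result follows by summing geometric series. ∎

**Lemma 6.** *Let $x,y\in\Omega\setminus S$ and $q=A\,\delta V(x)+B\,\delta V(y)$. Then $\|q\|\le C\|q_+\|$. Moreover, $\|(\pm\delta V(x))_+\|\ge c\,\ell(x)^{\mu-\sigma}$.*

*Proof.* *One scale.* For $\xi,\eta\in Q_2$ put
$$q_0=A\,\delta V(\xi)+B\,\delta V(\eta),\qquad \Delta=|A+B|+|B|\min(1,|\xi-\eta|/r).$$
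We claim that
$$|q_0|\le C\Delta,\qquad \int_{Q_9\setminus Q_1}(q_0)_+\,d\nu\ge c\Delta. \tag{11}$$
The first bound holds because $V$ is bounded and Lipschitz.

For the second, the function $z\mapsto AW(\xi+z)+BW(\eta+z)$ is supported in a set $E\subset Q_9\cap\{z\cdot e_1\ge2\}$ of volume at most $2r^d$. By Lemma 4, its positive part has integral at least $c_0r^d\Delta$. On $E$ it differs from $q_0$ by $A\,\delta R(\xi)+B\,\delta R(\eta)$, which is $o(1)\Delta$ by (7). This proves (11).

*All scales.* By symmetry assume $j(y)\le j(x)$, and put $m=\max(j(y)-1,0)$. For $i\le m$, the level-$i$ coordinates $\xi_i,\eta_i$ of $x,y$ lie in $Q_2$. Let $\Delta_i$ be the corresponding value of $\Delta$. The sets $r^i(Q_9\setminus Q_1)$ are disjoint, so (10) and (11) give
$$\|q_+\|\ge c\sum_{i\le m}\Delta_ir^{i(\mu-\sigma)}\ge c\int_{\mathbb R^d\setminus r^mQ_9}|q|\,d\nu. \tag{12}$$
Taking $y=x$, $A=\pm1$ and $B=0$ proves the last assertion of the lemma.

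Suppose $|\xi_m-\eta_m|\le r^2$. The point $\eta_m$ lies in no cell of level $2$, so by (9) its distance from $S$ is at least $4r^2$. Bounds on the derivatives of $V$ up to order three give
$$|q(r^mz)|\le C\Delta_mr^{m\mu}|z|^2\qquad(z\in Q_9).$$
Together with (12), this yields $\|q\|\le C\|q_+\|$.

Otherwise $\Delta_m\ge r|B|$. Then (12) and Lemma 5 give $\|B\,\delta V(y)\|\le C\|q_+\|$. The last assertion and Lemma 5 give
$$\|A\,\delta V(x)\|\le C\|(A\,\delta V(x))_+\|\le C\big(\|q_+\|+\|B\,\delta V(y)\|\big).$$
Again $\|q\|\le C\|q_+\|$. ∎

The next lemma is where the colouring is used.

**Lemma 7.** *Let $(A,B)\ne(0,0)$, $F=AV+B\Psi$ and $x\in Q_6$. In the homogeneous case, there is $z\in Q_8$ with $\delta F(x,z)>0$ under either of these conditions:*

- *(i) $x$ is not interior to a cell of level $1$, and either $x\in Q_2$ or $|A|\le|B|/4$;*
- *(ii) $x$ lies in the level-$1$ cell $\pi_p(Q_6)$, and $|A-\theta_pB|\ge r^\tau|B|/4$.*

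*In the general case, the same holds under (i) when $A=0$.*

*Proof.* If $|A|\ge5|B|$, then $x\in Q_2$. By (7) and (8), some $z\in Q_8$ has $\delta F(x,z)\ge(1-4/5-o(1))|A|>0$. We may therefore assume $F=s(\theta V+\Psi)$, with $s=\pm1$ and $|\theta|\le5$.

*Suppose $x\notin Q_{3/4}$.* Choose $z$ with $sw(x+z)=1$. Then $z\in Q_8$ and $w(x)=w(x-z)=0$, so $s\,\delta w(x,z)=1$. If $x\in Q_2$, then $\delta W(x,z)=0$. Otherwise $|\theta|\le1/4$, and $|\theta\,\delta W(x,z)|\le3/4$. By (7), $\delta F(x,z)\ge1/4-o(1)>0$.

*Suppose $x\in Q_{3/4}$.* Consider first the homogeneous case. We use only jumps with $|z|=O(nr)$. Put $G=F-sw-P(100+\theta^2)$, so that $\delta F(x,z)=\delta G(x,z)+o(r^\beta)$.

Every point involved has the form $y=\pi_p(\zeta)$, with $p\in Z\cap Q_1$ and $\zeta\in Q_{50}$. Write $t=|\theta-\theta_p|\le10$. The definitions of $V$ and $\Psi$ give
$$G(y)=P\big[ss_p\chi(\zeta)(100+\theta^2-t^2)-100-\theta^2\big]+sr^\beta\Psi(\zeta)+s(\theta-\theta_p)r^\mu V(\zeta)+O(r^2).$$
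Since $100+\theta^2-t^2\ge0$, we always have
$$G(y)\le-Pt^2+r^\beta|\Psi(\zeta)|+tr^\mu|V(\zeta)|+o(r^\beta). \tag{13}$$
Call $p$ *matched* if $s_p=s$ and $t\le r^\tau/|\log r|$. At least one colour has this property. If $p$ is matched and $\chi(\zeta)=1$, then
$$G(y)=sr^\beta w(\zeta)+o(r^\beta). \tag{14}$$

Under (ii), $x=\pi_p(\zeta)$ with $\zeta\in Q_6$ and $t\ge r^\tau/4$. Thus $Pt\ge25r^\mu$ and $r^\beta\le4tr^\mu$. By (C), choose $z\in Z$ so that $p+z$ and $p-z$ are both matched. Then (13) and (14) give
$$\delta F(x,z)\ge2Pt^2-5r^\beta-2tr^\mu\ge(50-20-2)\,tr^\mu>0.$$

Under (i), $x=\pi_p(\zeta')$ with $V(\zeta')=\Psi(\zeta')=0$, so $G(x)\le o(r^\beta)$ by (13). Write $2x=m+r\zeta_0$ with $m\in Z$ and $\zeta_0\in Q_{50}$. Take $\zeta$ from (6) and put $z_0=p+r\zeta-x=O(r)$. Then
$$x+z_0=p+r\zeta,\qquad x-z_0=(m-p)+r(\zeta_0-\zeta).$$
Both $\zeta$ and $\zeta_0-\zeta$ lie in $Q_{51}$. Reducing them modulo $100\mathbb Z^d$ into $Q_{50}$ therefore does not change the values of $w$. Hence $x\pm z_0=\pi_{p_\pm}(\zeta_\pm)$, where
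$$\chi(\zeta_\pm)=1,\qquad s\big(w(\zeta_+)+w(\zeta_-)\big)\ge c_0/2.$$
By (C), choose $z_1$ so that $p_++z_1$ and $p_--z_1$ are matched. Then (14) gives $\delta F(x,z_0+z_1)\ge(c_0/2-o(1))r^\beta>0$.

In the general case with $A=0$, we have $P=\theta=\theta_p=0$. Then (13) and (14) hold for every $p$, and the last argument works with $z_1=0$. ∎

From now on $r$ is fixed.

**Lemma 8.** *Let $x\in\Omega\setminus S$, $\ell=\ell(x)$ and $q=A\,\delta V(x)+B\,\delta\Psi_x(x)$. In the general case assume $A=0$. Then*
$$\|q_+\|\ge c\big(|A|\ell^{\mu-\sigma}+|B|\ell^{\beta-\sigma}\big).$$

*Proof.* The triples $(x,A,B)$ covered by Lemma 7 with $|A|+|B|=1$ form a compact set. On it, $\int_{Q_9}(\delta F(x))_+\,d\nu$ is positive, and it is lower semicontinuous by Fatou's lemma. So, under the hypotheses of Lemma 7,
$$\int_{Q_9}(\delta F(x))_+\,d\nu\ge c(|A|+|B|). \tag{15}$$

Now let $x$ be as in the statement. Let $j=j(x)$, let $\xi$ be the level-$j$ coordinate of $x$, and put $A'=A\ell^\mu$, $B'=B\ell^\beta$. By (10),
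$$q(\ell z)=\delta(A'V+B'\Psi)(\xi,z)\qquad(z\in Q_9).$$
If $j=0$ or $|A'|\le|B'|/4$, then $(\xi,A',B')$ satisfies (i), and (15) gives the claim.

Otherwise we use the parent cell. Let $p$ be the last index in the chart of $x$. By (10) at level $j-1$,
$$q(\ell z/r)=\delta(A''V+B''\Psi)(\pi_p\xi,z),\qquad B''=r^{-\beta}B',\quad A''=r^{-\mu}A'+\theta_pB''.$$
Here $|A''-\theta_pB''|=r^{-\mu}|A'|\ge r^\tau|B''|/4$, so (ii) holds. Since $|A''|+|B''|\ge c(|A'|+|B'|)$, the claim again follows from (15). ∎

### 3.4 The kernels

Let $u_t=V+t\Psi$. With $\pi$ the last chart of $x$, we have $u_t=(1-t\Theta_\pi)V+t\Psi_x$. By Lemmas 5 and 6, there is $t_0\in(0,1/20]$ such that, for $|t|\le t_0$ and $x\in\Omega\setminus S$,
$$c\,\ell(x)^{\mu-\sigma}\le\|(\pm\delta u_t(x))_+\|\le C\ell(x)^{\mu-\sigma}. \tag{16}$$
For a bounded even function $k(z)$ define
$$E(k;t,x)=\langle k,\delta u_t(x)\rangle-\kappa u_t(x).$$

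Let $q_1,q_2\in L^1(\nu)$ be even. By weak-* compactness, the set
$$\{(\langle k,q_1\rangle,\langle k,q_2\rangle):k\text{ even},\ 2\le k\le\Lambda_0\}$$
is compact and convex. Its support function at $(A,B)$ is $\Lambda_0\|q_+\|-2\|q_-\|$, where $q=Aq_1+Bq_2$. It therefore contains $(m_1,m_2)$ if
$$\Lambda_0\|q_+\|-2\|q_-\|\ge Am_1+Bm_2\qquad\text{for all }A,B.$$

We apply this with (16) and Lemmas 5, 6 and 8, noting that $\ell^{\mu-\sigma},\ell^{\beta-\sigma}\ge1$. There is one constant $\Lambda_0$ such that, for all $|t|\le t_0$ and $x,y\in\Omega\setminus S$, each of the following has an even solution $k$ with $2\le k\le\Lambda_0$:

- **(K1)** $E(k;t,x)=0$.
- **(K2)** $\langle k,\delta V(x)\rangle=\langle k,\delta V(y)\rangle=0$.
- **(K3)** $\langle k,\delta\Psi_y(y)\rangle=\kappa\Psi_y(y)$ and, in the homogeneous case, also $\langle k,\delta V(y)\rangle=\kappa V(y)$.

**Lemma 9.** *There is $L$ with the following property. For $|t|,|t'|\le t_0$ and $x,y\in\Omega\setminus S$, there are even $k,k'$ with values in $[1,\Lambda_0+1]$, and a number $f$, such that*
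$$E(k;t,x)+f=0=E(k';t',y)+f,\qquad \sup|k-k'|\le L|x-y|^\gamma.$$
*In the homogeneous case, $f=0$.*

*Proof.* Let $h=|x-y|$, and let $h_0>0$ be a small constant. If $h\ge h_0$, take $f=0$ and obtain $k$ and $k'$ separately from (K1).

Let $h<h_0$. By symmetry assume $\ell(x)\le\ell(y)$. Adding $e\,\operatorname{sign}(\delta u_t(x))/\|\delta u_t(x)\|$ to a kernel changes $E(\cdot\,;t,x)$ by exactly $e$. By (16), this *correction* has size at most $C|e|\,\ell(x)^{\sigma-\mu}$.

*Suppose $\ell(y)\ge h^{1-\gamma}$.* Take $k'$ from (K3). Then $E(k';s,y)$ does not depend on $s$. In the homogeneous case it is zero, and in the general case this follows from $\Psi_y=\Psi$. Call its value $-f$.

For small $h_0$ we have $h\le h^\gamma\ell(y)\le r\ell(y)$, so Lemma 5 gives
$$|E(k';t,x)+f|=|E(k';t,x)-E(k';t,y)|\le Ch\,\ell(y)^{\mu-1-\sigma}.$$
Obtain $k$ by correcting $k'$ at $(t,x)$. The correction has size at most $Ch/\ell(y)\le Ch^\gamma$.

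*Suppose $\ell(y)<h^{1-\gamma}$.* Take $f=0$ and $k^0$ from (K2). By Lemma 5,
$$|E(k^0;t,x)|=|t\langle k^0,\delta\Psi_x(x)\rangle-\kappa u_t(x)|\le C\ell(x)^{\beta-\sigma},$$
and similarly at $(t',y)$. Obtain $k$ and $k'$ by correcting $k^0$ at $(t,x)$ and $(t',y)$ respectively. Both corrections have size at most $C\ell(y)^\tau\le Ch^{(1-\gamma)\tau}=Ch^\gamma$.

For small $h_0$ all corrections have size at most $1$. ∎

### 3.5 The operator

Both controls range over $\big([-t_0,t_0]\times(\Omega\setminus S)\big)\cup\{*\}$. For $a=(t,x)$ and $b=(t',y)$, take $k,k',f$ from Lemma 9 and set
$$f_{ab}=f,\qquad k_{ab}(\xi,z)=k(z)+\min\Big(1,\frac{|\xi-x|}{|y-x|}\Big)\big(k'(z)-k(z)\big).$$
If $x=y$, then $k=k'$ and we set $k_{ab}=k$. Since $\min(1,s)\le s^\gamma$, these kernels satisfy (A1) and (A2).

If exactly one control is $*$, let $f_{ab}=0$ and let $k_{ab}$ be the kernel from (K1) for the other control. Finally, let $f_{**}=0$, $k_{**}=2$ and $c_{ab}\equiv\kappa$. Since $f_{a*}=f_{*b}=0$ for all $a,b$, we have $I0=0$, and (A3) holds.

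It remains to check that $u_t$ is a viscosity solution for $|t|\le t_0$.

*Let $x\in\Omega\setminus S$.* The expression in braces in (1), evaluated for $u_t$ at $x$, vanishes whenever one of the two controls is $(t,x)$. Hence $Iu_t(x)=0$. Since $u_t$ is smooth near $x$ and the kernels are positive, both viscosity inequalities hold at $x$.

*Let $x\in S$.* For every $j$ we can write $x=\pi(\xi)$, with $\pi$ of level $j$ and $\xi\in Q_2$. By (10),
$$\delta u_t(x,r^jz)=r^{j\mu}\big[(1-t\Theta_\pi)\,\delta V(\xi,z)+tr^{j\tau}\delta\Psi(\xi,z)\big],$$
and $1-t\Theta_\pi\ge1/2$. By (8), for all large $j$ and each sign there is $z\in Q_8$ with $\pm\delta u_t(x,r^jz)\ge r^{j\mu}/5$. Since $\mu<2$, no $C^2$ function touches $u_t$ at $x$ from either side. So the viscosity inequalities hold at $x$ as well.

By (7), $\Psi\not\equiv0$, and $\Psi$ is supported in $Q_{3/2}\subset\Omega$. The functions $u_t$ are therefore distinct solutions of (1) with the same smooth exterior data $W$. In the homogeneous case all $f_{ab}$ vanish. This proves Theorem 2. ∎
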